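\documentclass[10pt,a4paper,leqno]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\shc}{\mathcal C}
\newcommand{\shf}{\mathcal F}
\newcommand{\shb}{\mathcal B}
\newcommand{\sfk}{\mathsf k}

\title{Stochastic heat equations with distributional drift\\ and irregular multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
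\maketitle

\begin{abstract}
We study systems of stochastic heat equations on the circle, driven by multiplicative space-time white noise. The drift is a Besov distribution of index $-\beta$ and the noise coefficient is elliptic and H\"older continuous of order $\gamma$. We formulate the equation as a quasi-Stroock-Varadhan martingale problem and prove existence, uniqueness in law and stability whenever $\beta<\min(\gamma,3/2)$. With multiplicative noise, the previous result covered scalar equations with $\beta<1$ and a coefficient of class $C^4$.

We also show that, for systems, stability fails as soon as $\beta>\min(\gamma,3/2)$. The main tool for small $\gamma$ is a gradient estimate for a system of $N$ particles, which is uniform in $N$ and in the regularisation of the drift.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the system of stochastic heat equations
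\begin{equation}\label{eq:SHE}
\left\{\begin{array}{l}
\partial_tu_t(x)=\frac12\Delta u_t(x)+b(u_t(x))+\sigma(u_t(x))\dot W(t,x),\quad t\in[0,T],\ x\in\T,\\
u_0\in C(\T;\R^d)\ \text{given},
\end{array}\right.
\end{equation}
where $\T=\R/\mathbb Z$, the unknown takes values in $\R^d$ and $\dot W$ is an $\R^d$-valued space-time white noise. The matrix $\sigma$ is bounded, uniformly elliptic and H\"older continuous of order $\gamma>0$. The drift $b$ is a distribution in the Besov space $\shc^{(-\beta)+}(\R^d;\R^d)$, see Definition \ref{def:besov}.

Equation \eqref{eq:SHE} describes an elastic string, or equivalently a continuum of particles tied to their neighbours, in a medium where both the force and the temperature are irregular. The expression $b(u_t(x))$ has no pointwise meaning, and only its integrals in time and space can be defined. The question we address is which pairs $(\beta,\gamma)$ make \eqref{eq:SHE} well-posed in law. The answer is
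\begin{equation}\label{eq:range}
\beta<\min(\gamma,3/2).
\end{equation}

The question lies between two subjects, which have so far been developed separately. We recall their history briefly.
\begin{enumerate}
\item {\it Singular drifts.} For $d=1$ and $\sigma=1$, bounded measurable drifts were treated in \cite{GP}, and solutions with a measure as drift were constructed in \cite{BZ}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $\beta<1$ and weak existence for $\beta<3/2$. Butkovsky and Mytnik \cite{BM} then proved uniqueness in law for $\beta<3/2$. These results use that the noise term is Gaussian.

For multiplicative noise, measurable drifts appear in \cite{BGP}. The closest result to ours is due to Dareiotis, Holland and L\^e \cite{DHL}, who proved strong well-posedness for $d=1$, $\beta<1$ and $\sigma\in C^4$. The four derivatives are required by Malliavin calculus. For the finite-dimensional theory, which rests on the Kolmogorov equation, see \cite{FIR,ZZ}.

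\item {\it Irregular noise coefficients.} For $d=1$ and Lipschitz drift, pathwise uniqueness on the real line holds if $\gamma>3/4$ by \cite{MP}, and if $\gamma=3/4$ by \cite{LXY}. It can fail for $\gamma<3/4$ when $\sigma$ vanishes \cite{MMP}. Uniqueness in law for certain elliptic non-local coefficients was obtained in \cite{BP}. For elliptic coefficients as in \eqref{eq:SHE}, Han proved it for $\gamma>3/4$ in \cite{H1}, for $\gamma>2/3$ in \cite{H2} and, very recently, for every $\gamma>0$ in \cite{H3}. We do not use these results, and we claim no novelty when $b=0$.
\end{enumerate}
To our knowledge, for a non-constant $\sigma$ and a distributional $b$, neither existence nor uniqueness was known when $\beta\ge1$, or when $\sigma$ is not of class $C^4$.

Our framework adapts an idea of Bondi, Issoglio and Russo \cite{BIR}, their {\it quasi-Stroock-Varadhan} formulation. One extends the local time operator $g\mapsto\int_0^\cdot g(Z_r)dr$ continuously to distributions, and one keeps smooth test functions which do not depend on the drift. This allows us to test a solution of \eqref{eq:SHE} against the Kolmogorov equation of a different, finite-dimensional, system. We also obtain bounds independent of the number of particles by freezing, so that a few tagged particles solve a simpler problem. In \cite{BIR} a similar aim is pursued by conditioning on the other particles. Here the neighbours react strongly to the tagged particles, and conditioning would alter the noise. We freeze instead the coefficients of the tagged particles, and estimate the resulting error. No statement of \cite{BIR} is used in the proofs.

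We obtain four results.
\begin{enumerate}
\item Under \eqref{eq:range} the local time operator extends to $\shc^{(-\beta)+}$ and a solution exists, see Proposition \ref{pr:exist}.
\item For $\beta<\gamma\le1$, the semigroup of the $N$-particle approximation of \eqref{eq:SHE} satisfies a gradient estimate which involves $b$ only through its Besov norm and does not depend on $N$, see Theorem \ref{thm:grad}.
\item Under \eqref{eq:range} the solution is unique in law and depends continuously on $(\sigma,b,u_0)$. This is the main result, Theorem \ref{thm:main}. As in \cite{ABLM,BM,DHL}, uniqueness holds among solutions whose drift term has some time regularity, and we require less of it than those papers do.
\item Continuous dependence fails if $\gamma<\min(\beta,3/2)$, already for $d=1$. It also fails if $\beta>3/2$ and $d\ge2$, already for additive noise. See Theorem \ref{thm:sharp}.
\end{enumerate}
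We do not treat pathwise uniqueness, the boundary of \eqref{eq:range}, or scalar equations with $\min(\beta,\gamma)\ge3/2$.

The plan is as follows. Section \ref{sc:prelim} fixes the setting. Section \ref{sc:LT} contains the estimates on the local time operator. Section \ref{sc:MP} introduces the martingale problem, and proves existence, as well as uniqueness for $\gamma\ge1$. Section \ref{sc:PS} studies the particle system, which gives uniqueness for $\gamma\le1$ in Section \ref{sc:WP}. Section \ref{sc:sharp} concerns optimality. Some elementary proofs are collected in the appendices.

\section{Setting: definitions and recalled facts}\label{sc:prelim}

\subsection{Basic notation}

We work either on $\T$ or on the lattice $\T_N=(N^{-1}\mathbb Z)/\mathbb Z$, and $|x|$ is the distance from $x$ to $0$. On $\T_N$ we set
\[
\int f\,dx=\frac1N\sum_xf(x),\qquad \delta_x=N{\bf 1}_{\{x\}},\qquad \Delta f(x)=N^2\big(f(x+\tfrac1N)+f(x-\tfrac1N)-2f(x)\big).
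\]
White noise on $\T_N$ is defined by $\iint H\,dW=N^{-1/2}\sum_y\int H_r(y)dW^y_r$, where the $W^y$ are independent $d$-dimensional Brownian motions. On both spaces $P_t=e^{t\Delta/2}$ has kernel $p_t(x-y)$. We put $\ell(t)=\sqrt t\vee N^{-1}$, with $N=\infty$ on $\T$. For $0<t\le T\vee1$,
\begin{equation}\label{eq:kernel}
p_t(x)\le\frac C{\ell(t)}e^{-|x|/\ell(t)},\qquad \frac{ct}{\ell(t)}\le q(t):=\int_0^t\|p_r\|_{L^2}^2dr\le\frac{Ct}{\ell(t)},
\end{equation}
see Appendix \ref{app:A} for the lattice. On $\T$, with $p_r=0$ for $r\le0$, we also have the classical bound
\begin{equation}\label{eq:incr}
\int_0^T\!\!\int|p_{t-r}(x-z)-p_{s-r}(y-z)|^2dz\,dr\le C(|t-s|^{1/2}+|x-y|).
\end{equation}

We write $\|\cdot\|_m$ for the norm of $L^m(\P)$, where $m\ge2$. We set $\E_s=\E[\,\cdot\,|\shf_s]$ for $s\ge0$, and {\it by convention $\E_s=0$ for $s<0$}. The Burkholder-Davis-Gundy inequality and \eqref{eq:kernel} give
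\begin{equation}\label{eq:BDG}
\Big\|\int_s^t\!\!\int p_{t-r}(x-y)H_r(y)W(dr,dy)\Big\|_m\le C(t-s)^{1/4}\sup_{r,y}\|H_r(y)\|_m.
\end{equation}
For a field $K$ we denote $K_{s,t}=K_t-P_{t-s}K_s$. Since $K_{s,t}=P_{t-r}K_{s,r}+K_{r,t}$, moment bounds for $K_{s,t}$ on short intervals, uniform in $x$, extend to $[0,T]$. For martingale measures and for equations with Lipschitz coefficients we refer to \cite{Walsh}.

\subsection{Besov-H\"older spaces and assumptions}

\begin{definition}\label{def:besov}
Let $\chi$ be a smooth even function on $\R^d$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For a tempered distribution $g$ and $j\ge0$, let $g^j$ have Fourier transform $\chi(2^{-j}\cdot)\hat g$. Put $g_0=g^0$ and $g_j=g^j-g^{j-1}$. The space $\shc^{-\beta}$ is defined by the norm
\[
\|g\|_{-\beta}=\sup_{j\ge0}2^{-j\beta}\|g_j\|_\infty.
\]
We equip $\shc^{(-\beta)+}=\bigcup_{\alpha<\beta}\shc^{-\alpha}$ with the same norm.
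\end{definition}

If $g\in\shc^{(-\beta)+}$ then $\|g^j-g\|_{-\beta}\to0$, so the space $C_b$ of bounded continuous functions is dense in $\shc^{(-\beta)+}$. For $\gamma\in(0,1]$, $C^\gamma$ is the space of bounded $\gamma$-H\"older functions, which are Lipschitz if $\gamma=1$. For $\gamma\in(1,2)$ it is the space of bounded functions with gradient in $C^{\gamma-1}$.

By Lemmata 2.1 and 2.4 of \cite{BCD}, $\|\nabla^kg_j\|_\infty\le C2^{jk}\|g_j\|_\infty$. Moreover, if $G$ is a centred Gaussian vector with covariance at least $v\,{\rm Id}$, then
\begin{equation}\label{eq:smooth}
\|\E\nabla^kg_j(\cdot+G)\|_\infty\le C2^{jk}e^{-c4^jv}\|g_j\|_\infty,\qquad j\ge1,\ k\le3.
\end{equation}

The following assumptions are in force, except in Section \ref{sc:sharp}.

\begin{assumption}\label{ass:exp}
$0<\beta<\gamma<3/2$.
\end{assumption}
\begin{assumption}\label{ass:sigma}
$\sigma$ takes values in the symmetric $d\times d$ matrices, $\sigma\ge\Lambda^{-1}{\rm Id}$ and $\|\sigma\|_{C^\gamma}\le\Lambda$. We set $a=\sigma^2$.
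\end{assumption}
\begin{assumption}\label{ass:b}
$b\in\shc^{(-\beta)+}(\R^d;\R^d)$ and $\|b\|_{-\beta}\le\Lambda$.
\end{assumption}

One may always lower $\gamma$, so Assumption \ref{ass:exp} covers all of \eqref{eq:range}. Symmetry is no restriction, since the martingale problem only involves $\sigma\sigma^\top$, whose square root is again in $C^\gamma$. Unless otherwise indicated, constants $C,c>0$ depend only on $d,T,\beta,\gamma,\Lambda$ and $m$. They never depend on $N$, nor on the higher derivatives of a coefficient which is assumed to be smooth.

\begin{notation}
We set $\eps=(\gamma-\beta)/6$ and $\tau_j=2^{-4(1-\eps)j}$.
\end{notation}

Thus $\tau_j$ is slightly longer than the time the solution needs to move by $2^{-j}$. Since $\beta\le3/2-6\eps$,
\begin{equation}\label{eq:exp1}
2^{j\beta}\tau_j^{3/8}\le2^{-\eps j},\qquad 2^{j\beta}\tau_j^{1/2}\le2^{-(1/2+4\eps)j}.
\end{equation}
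If $\gamma\le1$, then $\beta\le1-6\eps$ and
\begin{equation}\label{eq:exp2}
2^{j\beta}\tau_j^{1/4}\le2^{-\eps j},\qquad 2^{j\beta}\tau_j^{1/2}\le2^{-(1+\eps)j}.
\end{equation}

\section{Estimates on the local time operator}\label{sc:LT}

\subsection{One frequency block}

\begin{definition}
A continuous adapted field $u$ on $\T$ or $\T_N$ is \emph{admissible}, with drift term $K$, if
\begin{equation}\label{eq:mild}
u_t=P_tu_0+K_t+I_t,\qquad I_t(x)=\int_0^t\!\!\int p_{t-r}(x-y)\sigma(u_r(y))W(dr,dy).
\end{equation}
Its \emph{local time operator} is $A_t(g)=\int_0^tP_{t-r}[g(u_r)]dr$, for $g\in C_b$. We set
\[
[K]_{m,\theta}=\sup_x\sup_{0<t-s\le\theta}(t-s)^{-(1+\gamma)/4}\|K_{s,t}(x)\|_m.
\]
\end{definition}

The next lemma is where the condition $\beta<\gamma$ enters. For $\gamma\le1$ its proof is the short-time Gaussian approximation of \cite{FP,DR}. For $\gamma>1$ we add one term in the second Wiener chaos.

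\begin{lemma}\label{lm:block}
Let $u$ be admissible on $\T$, or on $\T_N$ with $N\ge4^j$. Then, for all $t,x$ and $g\in\shc^{-\beta}$,
\[
\|\E_{t-\tau_j}g_j(u_t(x))\|_m\le C2^{-\eps j}\|g\|_{-\beta}(1+[K]_{m,\tau_j}).
\]
\end{lemma}

\begin{proof}
We may suppose that $j\ge1$ and $s:=t-\tau_j\ge0$. Write $\tau=\tau_j$, $L=1+[K]_{m,\tau}$ and $\mu=2^j\tau^{1/4}=2^{\eps j}$. For $r\in[s,t]$ put
\[
\bar u_r=P_{r-s}u_s,\qquad G_r(y)=\int_s^r\!\!\int p_{r-r'}(y-z)\sigma(\bar u_{r'}(z))W(dr',dz).
\]
Since $\tau\ge N^{-2}$, conditionally on $\shf_s$ the vector $G=G_t(x)$ is centred Gaussian with covariance at least $c\tau^{1/2}{\rm Id}$. With $\bar u=\bar u_t(x)$, \eqref{eq:smooth} gives
\begin{equation}\label{eq:b1}
|\E_s\nabla^kg_j(\bar u+G)|\le C2^{jk}e^{-c\mu^2}\|g_j\|_\infty.
\end{equation}
We have $u_r-\bar u_r=K_{s,r}+I_{s,r}$. A first use of \eqref{eq:BDG} shows that $\|u_r(y)-\bar u_r(y)\|_m\le CL\tau^{1/4}$. A second use, with the integrand $\sigma(u)-\sigma(\bar u)$, gives
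\begin{equation}\label{eq:b2}
\|u_r(y)-\bar u_r(y)-G_r(y)\|_m\le CL\tau^{(1+\gamma\wedge1)/4}.
\end{equation}
We claim that
\begin{equation}\label{eq:b3}
\|\E_sg_j(u_t(x))\|_m\le C\|g_j\|_\infty\big(\mu^3e^{-c\mu^2}+L\mu^2\tau^{\gamma/4}\big).
\end{equation}
If $\gamma\le1$, this follows from \eqref{eq:b1} with $k=0$, \eqref{eq:b2} and $\|\nabla g_j\|_\infty\le C2^j\|g_j\|_\infty$.

If $\gamma>1$, let
\[
G'=\int_s^t\!\!\int p_{t-r}(x-y)\big(G_r(y)\cdot\nabla\big)\sigma(\bar u_r(y))W(dr,dy),\qquad R=u_t(x)-\bar u-G-G'.
\]
Then $\E_s|G'|^2\le C\tau$. At each point,
\[
|\sigma(u_r)-\sigma(\bar u_r)-(G_r\cdot\nabla)\sigma(\bar u_r)|\le C|u_r-\bar u_r-G_r|+C|G_r|^\gamma.
\]
By \eqref{eq:b2} the right-hand side has $L^m$ norm at most $CL\tau^{\gamma/4}$. Hence $\|R\|_m\le CL\tau^{(1+\gamma)/4}$. Taylor's formula gives
\[
|g_j(u_t(x))-g_j(\bar u+G)-(G'\cdot\nabla)g_j(\bar u+G)|\le C\|g_j\|_\infty(2^j|R|+4^j|G'|^2),
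\]
which contributes at most $C\|g_j\|_\infty L\mu^2\tau^{\gamma/4}$ to \eqref{eq:b3}. Conditionally on $\shf_s$, $G$ lies in the first Wiener chaos and $G'$ in the second. Two Gaussian integrations by parts therefore give, for $\varphi\in C_b^2(\R^d)$,
\[
\E_s[\varphi(\bar u+G)G']=\frac12\sum_{k,l}\E_s[\partial_{kl}\varphi(\bar u+G)]\,\E_s[G^kG^lG'].
\]
Since $|\E_s[G^kG^lG']|\le C\tau$, \eqref{eq:b1} with $k=3$ bounds $|\E_s(G'\cdot\nabla)g_j(\bar u+G)|$ by $C\mu^3e^{-c\mu^2}\|g_j\|_\infty$. This proves \eqref{eq:b3}.

Finally $2^{j\beta}\mu^2\tau^{\gamma/4}=2^{-(4-\gamma)\eps j}\le2^{-\eps j}$, and $e^{-c\mu^2}$ decays faster than any power of $2^{-j}$.
\end{proof}

We also need an elementary form of the martingale decomposition behind the stochastic sewing lemma \cite{Le}.

\begin{lemma}\label{lm:fluct}
For every progressive process $\xi$ and every $\tau>0$,
\[
\Big\|\int_s^t(\xi_r-\E_{r-\tau}\xi_r)dr\Big\|_m\le C\tau^{1/2}\Big(\int_s^t\|\xi_r\|_m^2dr\Big)^{1/2}.
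\]
\end{lemma}

\begin{proof}
Extend $\xi$ by zero outside $[s,t]$, and let $\zeta_k$ be the integral of $\xi_r-\E_{r-\tau}\xi_r$ over $[k\tau,(k+1)\tau]$. Then $\|\zeta_k\|_m^2\le4\tau\int_{k\tau}^{(k+1)\tau}\|\xi_r\|_m^2dr$. The variable $\zeta_k$ is $\shf_{(k+1)\tau}$-measurable, and $\E_{(k-1)\tau}\zeta_k=0$ for $k\ge1$. We bound $\zeta_0$ directly, and apply the Burkholder and Minkowski inequalities to the even and to the odd indices $k\ge1$.
\end{proof}

\subsection{Summing the blocks}

\begin{proposition}\label{pr:LT}
Let $u$ be admissible on $\T$. Then, for all $g\in\shc^{-\beta}$ and $j\ge0$,
\[
\|A_{s,t}(g_j)(x)\|_m\le C2^{-\eps j}\|g\|_{-\beta}(1+[K]_{m,t-s})(t-s)^{5/8}.
\]
\end{proposition}

\begin{proof}
Suppose $\|g\|_{-\beta}=1$. If $t-s<\tau_j$, the left-hand side is at most $2^{j\beta}(t-s)\le2^{j\beta}\tau_j^{3/8}(t-s)^{5/8}$. Otherwise we apply Lemma \ref{lm:fluct} to $\xi_r=P_{t-r}[g_j(u_r)](x)$ with $\tau=\tau_j$, and Lemma \ref{lm:block} to $\E_{r-\tau_j}\xi_r$. This gives the bound
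\[
C2^{j\beta}\tau_j^{1/2}(t-s)^{1/2}+C2^{-\eps j}(1+[K]_{m,t-s})(t-s),
\]
where $\tau_j^{1/2}(t-s)^{1/2}\le\tau_j^{3/8}(t-s)^{5/8}$. In both cases we conclude by \eqref{eq:exp1}.
\end{proof}

\begin{corollary}\label{cor:apriori}
Let $u$ be admissible on $[0,t_*]\times\T$, with $t_*\le T$ and $[K]_{m,T}<\infty$. Suppose that
\[
K_t=\sum_{j\le J}A_t(b_j)+\int_0^tP_{t-r}H_r\,dr,
\]
where $J\le\infty$ and $\sup_{r,x}\|H_r(x)\|_m\le1$. Then $\|K_{s,t}(x)\|_m\le C(t-s)^{5/8}$. In particular $[K]_{m,T}\le C$.
\end{corollary}

\begin{proof}
Proposition \ref{pr:LT} gives $\|K_{s,t}(x)\|_m\le C(1+[K]_{m,t-s})(t-s)^{5/8}$. Hence
\[
[K]_{m,\theta}\le C\theta^{(3-2\gamma)/8}(1+[K]_{m,\theta}).
\]
Since $\gamma<3/2$, we get $[K]_{m,\theta}\le1$ for a fixed small $\theta$. Consequently $[K]_{m,T}\le C$, and we insert this in the first bound.
\end{proof}

The proof of the next lemma is given in Appendix \ref{app:B}.

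\begin{lemma}\label{lm:reg}
Let $K$ be a continuous field on $[0,T]\times\T$ such that $K_0=0$ and $\|K_{s,t}(x)\|_m\le L(t-s)^{1/2}$ for all $s<t$ and $x$. Then
\[
\|K_t(x)-K_s(y)\|_m\le CL(|t-s|^{3/8}+|x-y|^{3/4}).
\]
If $m\ge8$, then moreover $\|\sup_{t,x}|K_t(x)|\|_m\le CL$.
\end{lemma}

\section{The quasi-Stroock-Varadhan martingale problem}\label{sc:MP}

\subsection{Formulation and dynamics}

Let $\Omega=C([0,T]\times\T;\R^d)$, with canonical process $Z$. Under a probability $\P$ we use the augmented canonical filtration. We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\T;\R^d)$, and $A_t(g)=\int_0^tP_{t-r}[g(Z_r)]dr$.

\begin{definition}\label{def:MP}
A probability $\P$ on $\Omega$ solves MP$(\sigma,b,u_0)$ if $Z_0=u_0$ almost surely and the following hold.
\begin{enumerate}
\item The operator $A$ extends from $C_b$ to a continuous linear map $A^\P$ on $\shc^{(-\beta)+}$. Its values are continuous adapted fields, with the topology of uniform convergence in probability. We set $K=A^\P(b)$.
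\item For every $\phi\in C^2(\T;\R^d)$,
\[
M_t^\phi=\langle Z_t-K_t-u_0,\phi\rangle-\frac12\int_0^t\langle Z_r-K_r,\Delta\phi\rangle dr
\]
is a martingale with quadratic variation $\int_0^t\langle a(Z_r)\phi,\phi\rangle dr$.
\item For some $\kappa>(1+\beta)/4$ one has $\sup_x\sup_{s<t}(t-s)^{-\kappa}\|K_{s,t}(x)\|_2<\infty$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:class}
In the proofs of uniqueness, item 1 is used only through the fact that $A_t(b^j)(x)\to K_t(x)$ in probability for each $(t,x)$. They therefore also apply to the regularised solutions of \cite{ABLM,BM,DHL}. Item 3 is weaker than the conditions imposed there. For instance \cite{BM} requires $\kappa=5/8$ and all moments, and \cite{DHL} requires $\kappa\ge1/2+\beta/4$.
\end{remark}

\begin{lemma}\label{lm:dyn}
Let $\P$ solve MP$(\sigma,b,u_0)$. Then $Z$ is admissible, for some white noise $W$, with drift term $K$. Moreover $[K]_{2,T}\le C$ and, for all $J$,
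\begin{equation}\label{eq:tail}
\|A_{s,t}(b^J)(x)\|_2\le C(t-s)^{5/8},\qquad \|K_{s,t}(x)-A_{s,t}(b^J)(x)\|_2\le C2^{-\eps J}.
\end{equation}
\end{lemma}

\begin{proof}
The martingales $M^\phi$ define an orthogonal martingale measure $M$. By L\'evy's theorem $dW=\sigma(Z)^{-1}dM$ is a white noise. Item 2 is then the weak form of the linear heat equation for $Z-K$ with source $\sigma(Z)\dot W$, and its mild form is \eqref{eq:mild}.

By item 1, $K=\sum_jA(b_j)$. Choose $\gamma'\in(\beta,\gamma]$ with $(1+\gamma')/4\le\kappa$. Corollary \ref{cor:apriori}, with $\gamma'$ in place of $\gamma$, shows that item 3 holds with $\kappa=5/8$. Thus $[K]_{2,T}<\infty$, and the same corollary gives $[K]_{2,T}\le C$. Summing the bounds of Proposition \ref{pr:LT} gives \eqref{eq:tail}.
\end{proof}

\subsection{Compactness and existence}

We call a solution \emph{regular} if $[K]_{m,T}<\infty$ for every $m$.

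\begin{proposition}\label{pr:exist}
Let $(\sigma^{(n)},b^{(n)})$ satisfy Assumptions \ref{ass:sigma} and \ref{ass:b} with a common $\Lambda$. Suppose that $\sigma^{(n)}\to\sigma$ and $u_0^{(n)}\to u_0$ uniformly, and that $\|b^{(n)}-b\|_{-\beta}\to0$. Let $\P^n$ be a regular solution of MP$(\sigma^{(n)},b^{(n)},u_0^{(n)})$. Then $(\P^n)$ is tight, and every limit point is a regular solution of MP$(\sigma,b,u_0)$. In particular a regular solution exists.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:apriori}, $[K]_{m,T}\le C$ under every $\P^n$. For $g\in C_b$ we have $A(g)=\sum_jA(g_j)$, because $g^j\to g$ boundedly and pointwise. Proposition \ref{pr:LT} and Lemma \ref{lm:reg} then give, uniformly in $n$,
\begin{equation}\label{eq:unif}
\|A_{s,t}(g)(x)\|_m\le C\|g\|_{-\beta}(t-s)^{5/8},\qquad\big\|\sup_{t,x}|A_t(g)(x)|\big\|_8\le C\|g\|_{-\beta}.
\end{equation}
Tightness follows from Kolmogorov's criterion. We apply Lemma \ref{lm:reg} to $K$, and \eqref{eq:incr} to the stochastic integral in \eqref{eq:mild}.

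Let $\P^n\to\P$ along a subsequence. For $g\in C_b$, $A(g)$ is a continuous map from $\Omega$ to $\Omega$. So \eqref{eq:unif} holds under $\P$, by lower semicontinuity. By density this gives items 1 and 3 of Definition \ref{def:MP}, as well as regularity.

By \eqref{eq:unif}, replacing $A^{\P^n}(b^{(n)})$ and $A^\P(b)$ by $A(b^J)$ costs at most $C\|b^{(n)}-b\|_{-\beta}+C\|b-b^J\|_{-\beta}$. Hence the law of $(Z,K)$ under $\P^n$ converges to its law under $\P$. The processes $M^\phi$ have moments bounded uniformly in $n$. The martingale property of $M^\phi$ and of $(M^\phi)^2-\int_0^\cdot\langle a^{(n)}(Z_r)\phi,\phi\rangle dr$ therefore passes to the limit, which proves item 2.

For existence, let $\sigma^{(n)}$ be a mollification of $\sigma$ by a smooth probability density, and let $b^{(n)}=b^n$. The law of the classical solution of the corresponding equation is a regular solution, item 1 being a consequence of \eqref{eq:unif}.
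\end{proof}

\subsection{Uniqueness for a Lipschitz noise coefficient}

We use here the generalised coupling of \cite{KS}, which was applied to the stochastic heat equation in \cite{H1} and, for distributional drifts with additive noise, in \cite{BM}. The point is that Lemma \ref{lm:block} can be applied to the two coupled fields separately. No derivative of the driftless flow is needed.

\begin{proposition}\label{pr:uniq1}
If $\gamma\ge1$, then MP$(\sigma,b,u_0)$ has at most one solution.
\end{proposition}

\begin{proof}
Let $\P$ be a solution, and let $W$ be given by Lemma \ref{lm:dyn}. Fix a large $J$ and put $\lambda=2^{\eps J/2}$. Let $v$ solve the equation with Lipschitz coefficients
\[
\partial_tv=\tfrac12\Delta v+b^J(v)+\lambda(Z-v)+\sigma(v)\dot W,\qquad v_0=u_0.
\]
Set $w=Z-v$ and $D(t)=\sup_{s\le t,\,x}\|w_s(x)\|_2$. This function is finite and $D(0)=0$. It is continuous, since $\|w_{s,t}(x)\|_2\le C_J(t-s)^{1/4}$. Let $t_*$ be the largest $t\le T$ such that $\lambda D(t)\le1$. On $[0,t_*]$, Corollary \ref{cor:apriori} applies to $v$ with $H=\lambda w$. So Lemma \ref{lm:block} holds for both $Z$ and $v$, with constants independent of $J$.

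\emph{Step 1: the control is small.} Put $R=K-A(b^J)$. By \eqref{eq:tail}, $\|R_t(x)\|_2\le C\lambda^{-2}$. Writing the equation for $w-R$ with the semigroup $e^{-\lambda t}P_t$, we find
\begin{align*}
w_t(x)={}&R_t(x)-\lambda\int_0^te^{-\lambda(t-r)}P_{t-r}R_r(x)dr+\sum_{j\le J}\int_0^t\xi^j_r\,dr\\
&+\int_0^t\!\!\int e^{-\lambda(t-r)}p_{t-r}(x-y)\big(\sigma(Z_r(y))-\sigma(v_r(y))\big)W(dr,dy),
\end{align*}
where $\xi^j_r=e^{-\lambda(t-r)}P_{t-r}[b_j(Z_r)-b_j(v_r)](x)$. Let $t\le t_*$. In $L^2$, the terms containing $R$ are bounded by $C\lambda^{-2}$, and the stochastic integral by $C\lambda^{-1/4}D(t_*)\le C\lambda^{-5/4}$. Next,
\begin{align*}
\|\xi_r^j\|_2&\le Ce^{-\lambda(t-r)}2^{j\beta}\min(1,2^j/\lambda),\\
\|\E_{r-\tau_j}\xi_r^j\|_2&\le Ce^{-\lambda(t-r)}\min(2^{-\eps j},2^{3j}/\lambda).
\end{align*}
The second line combines the first with Lemma \ref{lm:block}. By Lemma \ref{lm:fluct} and \eqref{eq:exp1},
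\begin{align*}
\sum_{j\le J}\Big\|\int_0^t\xi^j_r\,dr\Big\|_2
&\le\frac C{\sqrt\lambda}\sum_j2^{-(1/2+4\eps)j}\Big(\frac{2^j}\lambda\Big)^{1/2+\eps}+\frac C\lambda\sum_j\min\Big(2^{-\eps j},\frac{2^{3j}}\lambda\Big)
\le C\lambda^{-1-\eps/4},
\end{align*}
where the last sum is split at $2^j=\lambda^{1/4}$. Thus $\lambda D(t_*)\le C\lambda^{-\eps/4}$. For large $J$ this forces $t_*=T$, and
\begin{equation}\label{eq:D}
\lambda D(T)\le C\lambda^{-\eps/4}.
\end{equation}

\emph{Step 2: removing the control.} Let $\eta=\lambda\sigma(v)^{-1}w$, and let $\varsigma$ be the first time at which $\int_0^t\|\eta_r\|_{L^2}^2dr=\lambda^{-\eps/4}$. By \eqref{eq:D}, $\P(\varsigma\le T)\le C\lambda^{-\eps/4}$. By Girsanov's theorem, $\dot W+\eta{\bf 1}_{[0,\varsigma]}$ is a white noise under an equivalent probability $\tilde\P$. Pinsker's inequality gives $\|\tilde\P-\P\|_{TV}\le C\lambda^{-\eps/8}$.

Let $\tilde v$ solve \eqref{eq:SHE} with drift $b^J$, driven by this noise. The coefficients are Lipschitz, so $\tilde v=v$ up to time $\varsigma$, and the law $\P^J$ of $\tilde v$ under $\tilde\P$ depends only on $(\sigma,b^J,u_0)$. The total variation distance between $\P^J$ and the law of $v$ under $\P$ tends to $0$, and so does $D(T)$. Hence the finite-dimensional distributions of $\P$ are the limits of those of $\P^J$.
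\end{proof}

\begin{remark}
For $\gamma<1$, the stochastic integral in Step 1 is only bounded by $C\lambda^{-1/4-\gamma}$. This is not $o(1/\lambda)$ when $\gamma\le3/4$, so a different argument is needed.
\end{remark}

\section{The particle system}\label{sc:PS}

In this section $\gamma\le1$ and, in addition to Assumption \ref{ass:sigma}, $\sigma\in C_b^\infty$. For $f\in C_b^\infty(\R^d;\R^d)$ we consider the lattice approximation of \cite{Gy}, that is the system of $N$ particles
\begin{equation}\label{eq:PS}
dX_t(x)=\big(\tfrac12\Delta X_t(x)+f(X_t(x))\big)dt+\sqrt N\sigma(X_t(x))dW_t^x,\qquad x\in\T_N.
\end{equation}

\begin{notation}
Let $E_N=(\R^d)^{\T_N}$. For $V\in C_b^2(E_N)$ we write $D_xV=N\nabla_{u(x)}V$, which is the gradient in the direction $\delta_x$. We set $|V|_0=\|V\|_\infty$ and, for $k=1,2$,
\[
|V|_k=\sup\big\{|D^kV(u)(\phi_1,\ldots,\phi_k)|:\ u\in E_N,\ \|\phi_i\|_{L^1}\le1\big\}.
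\]
By multilinearity it suffices to take $\phi_i=\delta_{x_i}e_i$, with unit vectors $e_i\in\R^d$.
\end{notation}

The generator of \eqref{eq:PS} is
\[
\mathcal LV(u)=\int\Big[\big(\tfrac12\Delta u(x)+f(u(x))\big)\cdot D_xV(u)+\tfrac12a(u(x)):D_x^2V(u)\Big]dx.
\]
Its semigroup $Q_t$ preserves $C_b^\infty(E_N)$. For $F$ in this space, $V_t=Q_tF$ is a classical solution of $\partial_tV=\mathcal LV$, and $|V_t|_k$ is locally bounded in $t$. We need bounds which do not depend on $N$. For smooth coefficients, related dimension-free estimates were proved in \cite{BD}. Taylor's formula gives
\begin{equation}\label{eq:landau}
|V|_1\le2\alpha^{-1}|V|_0+\alpha|V|_2,\qquad\alpha>0.
\end{equation}

\subsection{The frozen particle system}

We shall freeze the coefficients in a region slightly wider than a parabola. The next lemma says that the heat kernel can be confined to this region at a negligible cost. Its proof is given in Appendix \ref{app:A}.

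\begin{lemma}\label{lm:profile}
Let $\rho(s)=2\ell(s)^{1-\eps/4}$. There is a Lipschitz path $(h_s)_{s\in[0,1]}$ of functions on $\T_N$, with $h_0=\delta_0$ and $0\le h_s\le p_s$, such that $\psi_s:=(\partial_s-\frac12\Delta)h_s$ satisfies $|\psi_s|\le Cs^{1/2}\ell(s)$. Both $h_s(x)$ and $\psi_s(x)$ vanish for $|x|>3\rho(s)$.
\end{lemma}

The next proof combines a Bismut-type integration by parts with a dyadic comparison, as in the proof of Schauder's estimates in \cite{Wang}.

\begin{proposition}\label{pr:freeze}
Let $B\ge1\vee\|f\|_{C^\eps}$, $F\in C_b^\infty(E_N)$ and $V_t=Q_tF$. For $0<\theta\le t\wedge B^{-4/3}$ and $i\in\{0,1,2\}$,
\begin{equation}\label{eq:freeze}
|V_t|_2\le C\theta^{-3(2-i)/4}|V_{t-\theta}|_i+C\theta^{\eps/8}\sup_{t-\theta\le r\le t}\big(|V_r|_2+B|V_r|_1\big)+C|F|_0.
\end{equation}
\end{proposition}

\begin{proof}
Denote the supremum in \eqref{eq:freeze} by $S$. Fix $u\in E_N$, two sites $x_1,x_2$ and two unit vectors $e_1,e_2$. Put
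\[
\bar u_s=P_su,\qquad h^n_s=h_s(\cdot-x_n)e_n\quad(n=1,2),\qquad\Gamma_s=\{y:|y-x_1|\wedge|y-x_2|\le3\rho(s)\}.
\]
Let $v$ start from $u$ and solve \eqref{eq:PS} with the following change: whenever $y\in\Gamma_s$, the coefficients $f(v_s(y))$ and $\sigma(v_s(y))$ are replaced by the deterministic values $f(\bar u_s(y))$ and $\sigma(\bar u_s(y))$. For $s\le\theta$,
\begin{equation}\label{eq:close}
\|v_s(y)-\bar u_s(y)\|_2\le Cs^{1/4}+Bs\le Cs^{1/4}.
\end{equation}
We study
\[
\Phi(s)=\E\big[D^2V_{t-s}(v_s)(h_s^1,h_s^2)\big],\qquad0\le s\le\theta.
\]
This function is continuous, and $\Phi(0)=D^2V_t(u)(\delta_{x_1}e_1,\delta_{x_2}e_2)$ is the quantity to be bounded.

\emph{Step 1: integration by parts.} Let $k$ be a deterministic Lipschitz path in $E_N$ with $k_0=0$. Suppose that $k_s$ and $\eta_s:=\sigma(\bar u_s)^{-1}(\partial_s-\frac12\Delta)k_s$ vanish outside $\Gamma_s$. Adding $k$ to $v$ changes none of the nonlinear coefficients: inside $\Gamma_s$ they are frozen, and outside $\Gamma_s$ we have $k_s=0$. So $v+k$ solves the frozen system driven by $\dot W+\eta$. The Cameron-Martin theorem gives
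\begin{equation}\label{eq:CM}
\E\Psi(v_s+k_s)=\E\Big[\Psi(v_s)\exp\Big(W_s(\eta)-\frac12\int_0^s\|\eta_r\|_{L^2}^2dr\Big)\Big],\qquad W_s(\eta)=\int_0^s\!\!\int\eta\cdot dW.
\end{equation}
For $0<\tau\le\theta$ we take $k_s^n=(s/\tau\wedge1)h_s^n$. The corresponding controls are
\[
\eta_s^n=\sigma(\bar u_s)^{-1}\big(\tau^{-1}{\bf 1}_{\{s\le\tau\}}h_s+(s/\tau\wedge1)\psi_s\big)(\cdot-x_n)e_n.
\]
By \eqref{eq:kernel} and Lemma \ref{lm:profile}, their space-time $L^2$ norms satisfy
\begin{equation}\label{eq:cost}
\|\eta^n{\bf 1}_{[0,\tau]}\|_{L^2}\le C(\tau\ell(\tau))^{-1/2}\le C\tau^{-3/4},\qquad\|\eta^n{\bf 1}_{[\tau,2\tau\wedge\theta]}\|_{L^2}\le C\tau\ell(\tau).
\end{equation}
We use \eqref{eq:CM} with $k=\alpha_1k^1+\alpha_2k^2$ and differentiate at $\alpha_1=\alpha_2=0$. For $\tau\le s\le\theta$ and $\Psi\in C_b^\infty(E_N)$ this yields
\begin{equation}\label{eq:IBP}
\E[D\Psi(v_s)h^1_s]=\E[\Psi(v_s)W_s(\eta^1)],\qquad\E[D^2\Psi(v_s)(h_s^1,h_s^2)]=\E[\Psi(v_s)\Theta_s],
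\end{equation}
where $\Theta_s=W_s(\eta^1)W_s(\eta^2)-\E[W_s(\eta^1)W_s(\eta^2)]$.

Take $\tau=s=\theta$ and recall that $\|h_\theta^n\|_{L^1}\le1$. Integrating by parts $2-i$ times, we obtain
\begin{equation}\label{eq:top}
|\Phi(\theta)|\le C\theta^{-3(2-i)/4}|V_{t-\theta}|_i.
\end{equation}

\emph{Step 2: comparing two scales.} Let $2\tau\le\theta$. We use the same controls at times $\tau$ and $2\tau$. By \eqref{eq:cost},
\[
\|\Theta_\tau\|_2\le C(\tau\ell(\tau))^{-1},\qquad\|\Theta_{2\tau}-\Theta_\tau\|_2\le C\tau^{1/2}.
\]
So \eqref{eq:IBP} gives
\[
|\Phi(2\tau)-\Phi(\tau)|\le\big|\E\big[\Theta_\tau\big(V_{t-2\tau}(v_{2\tau})-V_{t-\tau}(v_\tau)\big)\big]\big|+C\tau^{1/2}|F|_0.
\]
The generator of $v$ differs from $\mathcal L$ only on $\Gamma_s$. By It\^o's formula, $V_{t-2\tau}(v_{2\tau})-V_{t-\tau}(v_\tau)$ is the sum of a martingale increment and of
\[
\int_\tau^{2\tau}\!\!\int_{\Gamma_s}\Big[\tfrac12\big(a(\bar u_s(y))-a(v_s(y))\big):D_y^2V_{t-s}(v_s)+\big(f(\bar u_s(y))-f(v_s(y))\big)\cdot D_yV_{t-s}(v_s)\Big]dy\,ds.
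\]
The martingale increment is orthogonal to $\Theta_\tau$, which is $\shf_\tau$-measurable. The set $\Gamma_s$ has measure at most $C\ell(\tau)^{1-\eps/4}$, and $\|a\|_{C^\eps}\le C$. By \eqref{eq:close}, the last display has $L^2$ norm at most $C\tau\ell(\tau)^{1-\eps/4}\tau^{\eps/4}S$. Since $\ell(\tau)\ge\tau^{1/2}$, we conclude that
\[
|\Phi(2\tau)-\Phi(\tau)|\le C\tau^{\eps/8}S+C\tau^{1/2}|F|_0.
\]
Summing over $\tau=\theta/2,\theta/4,\ldots$ and adding \eqref{eq:top} proves \eqref{eq:freeze}.
\end{proof}

\begin{corollary}\label{cor:freeze}
There are $t_1\in(0,1]$ and $C_0\ge1$, independent of $B$ and $N$, such that the following hold when $|F|_0\le1$.
\begin{itemize}
\item[(i)] If $t\le t_1\wedge B^{-4/3}$, then $|V_t|_1\le C_0t^{-3/4}$.
\item[(ii)] If $t\le t_1\wedge B^{-4/3}$ and $|F|_2\le1$, then $|V_t|_2\le CB^2$.
\item[(iii)] Let $t_*\le t_1$ and $\sfk\ge1$. If $|V_t|_1\le\sfk t^{-3/4}$ on $(0,t_*]$, then $|V_t|_2\le C\sfk t^{-3/4}(B+t^{-3/4})$ on $(0,t_*]$.
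\end{itemize}
\end{corollary}

\begin{proof}
We apply \eqref{eq:freeze} with the following parameters and weights $\omega$:
\[
\begin{array}{llll}
\text{(i)}&\theta=t/2,&i=0,&\omega(t)=t^{-3/2};\\
\text{(ii)}&\theta=t,&i=2,&\omega(t)=B^2;\\
\text{(iii)}&\theta=(t/2)\wedge B^{-4/3},&i=1,&\omega(t)=\sfk t^{-3/4}(B+t^{-3/4}).
\end{array}
\]
In the first two cases, \eqref{eq:landau} gives $B|V_r|_1\le2B^2+|V_r|_2$, and $B^2\le\omega(t)$. In the third, $B|V_r|_1\le\omega(r)$. In all cases $\omega\ge1$, and $\omega(r)\le4\omega(t)$ for $r\in[t-\theta,t]$. Let $S'$ be the supremum of $|V_t|_2/\omega(t)$ over the relevant interval. It is finite and satisfies $S'\le C+Ct_1^{\eps/8}S'$. For small $t_1$ we get $S'\le C$. This proves (ii) and (iii), and (i) follows from \eqref{eq:landau} with $\alpha=t^{3/4}$.
\end{proof}

\subsection{A gradient estimate uniform in the drift}

A block $b_j$ appears in the generator multiplied by $D_yV$. To use its oscillations we must show that $D_yV$ hardly moves during a time $\tau$. The noise has size $\tau^{1/4}$ in $L^1$, but the next lemma shows that its effect on $D_yV$ is only of order $\tau^{1/2}$.

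\begin{lemma}\label{lm:osc}
Let $M(x)$, $x\in\T_N$, be mutually orthogonal continuous $\R^d$-valued martingales with $d[M(x)]_r\le CN\,{\rm Id}\,dr$. Let
\[
Y=\bar Y+\int_s^tP_{t-r}dM_r+R,
\]
where $\bar Y$ and $R$ are $E_N$-valued and $\bar Y$ is $\shf_s$-measurable. Then, for $V\in C_b^2(E_N)$ and $y\in\T_N$,
\[
\E|D_yV(Y)-D_yV(\bar Y)|\le C|V|_2\big((t-s)^{1/2}+\E\|R\|_{L^1}\big).
\]
\end{lemma}

\begin{proof}
The map $D_yV$ is $|V|_2$-Lipschitz for the $L^1$ norm, so we may suppose $R=0$. Let $\alpha=(t-s)^{1/2}$, let $e$ be a unit vector, and put $G=\alpha^{-1}(V(\cdot+\alpha\delta_ye)-V)$. Then
\[
|G-e\cdot D_yV|_0\le\alpha|V|_2,\qquad|G|_1\le|V|_2,\qquad|G|_2\le2\alpha^{-1}|V|_2.
\]
We apply It\^o's formula to $G$ along the process
\[
r\mapsto\bar Y+\frac1N\sum_z\int_s^rp_{t-r'}(\cdot-z)dM_{r'}(z).
\]
Each kernel has $L^1$ norm one. By orthogonality, the martingale part has quadratic variation at most $C\alpha^2|G|_1^2$, and the second order term is at most $C\alpha^2|G|_2$. Hence $\E|G(Y)-G(\bar Y)|\le C\alpha|V|_2$.
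\end{proof}

We denote by $Q^j$ the semigroup of \eqref{eq:PS} with $f=b^j$. Since $\beta+\eps<1$, we may take $B=B_j:=C2^j$ for this drift.

\begin{theorem}\label{thm:grad}
Let $N\ge4^J$. For all $F\in C_b^\infty(E_N)$ and $0<t\le T$,
\[
|Q_t^JF|_1\le Ct^{-3/4}|F|_0,\qquad|Q_t^JF|_2\le C2^Jt^{-3/4}(|F|_0+|F|_2),
\]
where $C$ depends neither on $J$ nor on $N$.
\end{theorem}

\begin{proof}
Define
\[
\sfk(t_*)=1\vee\sup\big\{t^{3/4}|Q_t^jF|_1:\ j\le J,\ t\le t_*,\ F\in C_b^\infty(E_N),\ |F|_0\le1\big\}.
\]
By Corollary \ref{cor:freeze} (i), $\sfk(t_*)\le C_0$ for $t_*\le t_1\wedge B_J^{-4/3}$. By the semigroup property $\sfk(2t_*)\le2\sfk(t_*)$, so $\sfk$ is finite.

Fix $t\le t_*\le t_1$ and $|F|_0\le1$, and write $\sfk=\sfk(t_*)$ and $r_j=4^{-j}$. If $r_j\ge t/4$, then $B_j^{4/3}t\le Ct^{1/3}\le1$, provided $t_*$ is smaller than a fixed constant. For these $j$, which include $j=0$, we have $|Q_t^jF|_1\le C_0t^{-3/4}$. We now add the remaining blocks one at a time.

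\emph{Step 1: averaging one block.} Let $1\le j\le J$ and $\shb_jV(u)=\int b_j(u(y))\cdot D_yV(u)dy$. We claim that
\begin{equation}\label{eq:avg}
|Q^{j-1}_{\tau_j}\shb_jV|_0\le C2^{-\eps j}\big(|V|_1+2^{-j}|V|_2\big).
\end{equation}
Let $X$ solve \eqref{eq:PS} with $f=b^{j-1}$ and $X_0=u$. It is admissible. By \eqref{eq:exp1}, its drift term satisfies $|K_{r,s}|\le C2^{j\beta}(s-r)\le C(s-r)^{5/8}$ for $s-r\le\tau_j$. By Lemma \ref{lm:osc}, replacing $D_yV(X_{\tau_j})$ by the deterministic vector $D_yV(P_{\tau_j}u)$ changes $\E[b_j(X_{\tau_j}(y))\cdot D_yV(X_{\tau_j})]$ by at most $C2^{j\beta}\tau_j^{1/2}|V|_2$. Lemma \ref{lm:block} and \eqref{eq:exp2} now give \eqref{eq:avg}.

\emph{Step 2: adding one block.} Let $j\le J$ with $r_j<t/4$, and note that $\tau_j\le r_j$. With $V_r=Q_r^jF$, Duhamel's formula reads
\[
Q_t^jF-Q_t^{j-1}F=Q^{j-1}_{t-r_j}\big(Q_{r_j}^jF-Q_{r_j}^{j-1}F\big)+\int_{r_j}^tQ_{t-r}^{j-1}\shb_jV_r\,dr.
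\]
We estimate the seminorm $|\cdot|_1$ of three contributions.

On $[0,r_j]$, the relative entropy of the two particle systems is at most $C\|b_j\|_\infty^2r_j$, by Girsanov's theorem. Pinsker's inequality gives $|Q_{r_j}^jF-Q_{r_j}^{j-1}F|_0\le C2^{(\beta-1)j}$. So the first term contributes at most $C\sfk t^{-3/4}2^{-\eps j}$.

If $t-r\le2\tau_j$, then $r\ge t/2$ and $|\shb_jV_r|_0\le C2^{j\beta}\sfk t^{-3/4}$. By \eqref{eq:exp2}, this part of the integral contributes at most $C\sfk^2t^{-3/4}2^{j\beta}\tau_j^{1/4}\le C\sfk^2t^{-3/4}2^{-\eps j}$.

If $t-r>2\tau_j$, we write $Q^{j-1}_{t-r}=Q^{j-1}_{t-r-\tau_j}Q^{j-1}_{\tau_j}$. By \eqref{eq:avg} and Corollary \ref{cor:freeze} (iii), this part contributes at most
\[
C\sfk^22^{-\eps j}\int_{r_j}^t(t-r)^{-3/4}\big(r^{-3/4}+2^{-j}r^{-3/2}\big)dr\le C\sfk^22^{-\eps j}t^{-3/4}.
\]
Here we split the integral at $t/2$ and used $2^{-j}=r_j^{1/2}\le t^{1/2}$.

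\emph{Step 3: conclusion.} The indices of Step 2 satisfy $2^{-j}\le t_*^{1/2}$. Summing over them gives
\[
\sfk(t_*)\le C_0+Ct_*^{\eps/2}\sfk(t_*)^2.
\]
Fix a small $t_0$, independent of $J$ and $N$, such that $Ct_0^{\eps/2}(4C_0)^2\le C_0$. If $t_*\le t_0$ and $\sfk(t_*/2)\le2C_0$, then $\sfk(t_*)\le4C_0$, and the last display improves this to $\sfk(t_*)\le2C_0$. By induction along $t_*=2^{-n}t_0$ we get $\sfk(t_0)\le2C_0$. This is the first estimate for $t\le t_0$.

For $t\le t_0$, the second estimate follows from Corollary \ref{cor:freeze} (ii) if $B_J\le t^{-3/4}$, and from Corollary \ref{cor:freeze} (iii) otherwise. For $t>t_0$ we write $Q^J_tF=Q^J_{t_0}Q^J_{t-t_0}F$, and we apply the first estimate and Corollary \ref{cor:freeze} (iii) at time $t_0$.
\end{proof}

\section{Well-posedness of the martingale problem}\label{sc:WP}

\subsection{Testing a solution against the particle system}

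In this subsection $\gamma\le1$. For $y\in\T$, let $\underline y\in\T_N$ be such that $y\in[\underline y,\underline y+1/N)$. We identify $E_N$ with a space of step functions on $\T$, write $D_y=D_{\underline y}$, and let $\Pi$ be the operator of averaging over these cells. The lattice semigroup and kernel are now denoted by $P^N$ and $p^N$. By Appendix \ref{app:A}, $p_t^N(\underline x-\underline y)\to p_t(x-y)$ uniformly for each $t>0$. By \eqref{eq:kernel} and dominated convergence,
\begin{equation}\label{eq:LLT}
\lim_{N\to\infty}\sup_x\int_0^T\!\!\int|p_t^N(\underline x-\underline y)-p_t(x-y)|^2dy\,dt=0.
\end{equation}

Let $\sigma^N$ be a mollification of $\sigma$ at scale $1/N$ by a smooth probability density, and let $a^N=(\sigma^N)^2$. We write $Q^{J,N}$ for the semigroup of \eqref{eq:PS} with coefficients $\sigma^N$ and $b^J$. We call $F$ \emph{cylindrical} if $F(u)=\Psi(\langle u,\phi_1\rangle,\ldots,\langle u,\phi_k\rangle)$, with $\Psi\in C_b^\infty(\R^k)$ and continuous $\phi_i$. On $E_N$, the quantities $|F|_0,|F|_1,|F|_2$ are then bounded uniformly in $N$.

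\begin{proposition}\label{pr:test}
Let $\P$ solve MP$(\sigma,b,u_0)$, let $F$ be cylindrical, and let $s<t$. For every $\shf_s$-measurable $\Xi$ with $|\Xi|\le1$,
\[
\limsup_{N\to\infty}\Big|\E\Big[\Xi\big(F(Z_t)-Q_{t-s}^{J,N}F(\Pi Z_s)\big)\Big]\Big|\le C_F2^{-\eps J}.
\]
\end{proposition}

\begin{proof}
Fix $L>J$. We first build a semimartingale in $E_N$ which is close to $Z$. For $r\in[s,t]$ and $x\in\T_N$ put
\begin{gather*}
M_r(x)=N\int_s^r\!\!\int_x^{x+1/N}\sigma(Z_{r'}(y))W(dr',dy),\\
X_r=P_{r-s}^N\Pi Z_s+\int_s^rP_{r-r'}^N\Pi[b^L(Z_{r'})]dr'+\int_s^rP^N_{r-r'}dM_{r'}.
\end{gather*}
The martingales $M(x)$ are orthogonal, and $d[M(x)]_r=N\Pi[a(Z_r)](x)dr$. Replacing the lattice kernel by $p$ turns $X_r$ into $Z_r-K_{s,r}+A_{s,r}(b^L)$. So the convergence of the kernels and \eqref{eq:tail} give, for each $r>s$,
\begin{equation}\label{eq:XZ}
\limsup_{N\to\infty}\sup_y\|X_r(y)-Z_r(y)\|_2\le C2^{-\eps L}.
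\end{equation}

Let $N\ge4^J$ and $V_r=Q_{t-r}^{J,N}F$. By Theorem \ref{thm:grad},
\[
|V_r|_1+2^{-J}|V_r|_2\le C_F(t-r)^{-3/4}.
\]
In It\^o's formula for $V_r(X_r)$ the discrete Laplacians cancel. We obtain
\[
\E\big[\Xi\big(F(X_t)-V_s(\Pi Z_s)\big)\big]=S_0+\sum_{J<j\le L}S_j,
\]
where
\begin{align*}
S_0&=\int_s^t\!\!\int_\T\E\Big[\Xi\Big(\tfrac12\big(a(Z_r(y))-a^N(X_r(y))\big):D_y^2V_r(X_r)\\
&\hspace{3.5cm}+\big(b^J(Z_r(y))-b^J(X_r(y))\big)\cdot D_yV_r(X_r)\Big)\Big]dy\,dr,\\
S_j&=\int_s^t\!\!\int_\T\E\big[\Xi\,b_j(Z_r(y))\cdot D_yV_r(X_r)\big]dy\,dr.
\end{align*}
Since $a^N\to a$ uniformly, \eqref{eq:XZ} and Fatou's lemma give $\limsup_N|S_0|\le C_{F,J}2^{-\eps\gamma L}$. Likewise $\limsup_N\E|F(X_t)-F(Z_t)|\le C_F2^{-\eps L}$.

We turn to $S_j$. By \eqref{eq:exp2}, the times $r<s+\tau_j$ contribute at most $C_F2^{j\beta}\tau_j^{1/4}\le C_F2^{-\eps j}$. For $r\ge s+\tau_j$ we apply Lemma \ref{lm:osc} on $[r-\tau_j,r]$, with
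\[
\bar Y=P^N_{\tau_j}X_{r-\tau_j},\qquad R=\int_{r-\tau_j}^rP^N_{r-r'}\Pi[b^L(Z_{r'})]dr'.
\]
By \eqref{eq:LLT}, $R-A_{r-\tau_j,r}(b^L)$ tends to $0$ uniformly as $N\to\infty$. Thus \eqref{eq:tail} gives $\E\|R\|_{L^1}\le C\tau_j^{1/2}$ for all $j\le L$, once $N$ is large. So replacing $D_yV_r(X_r)$ by $D_yV_r(\bar Y)$ changes the integrand of $S_j$ by at most
\[
C_F2^{j\beta}\tau_j^{1/2}2^J(t-r)^{-3/4}\le C_F2^{-\eps j}(t-r)^{-3/4},
\]
where we used \eqref{eq:exp2} and $j>J$. The variable $\Xi D_yV_r(\bar Y)$ is $\shf_{r-\tau_j}$-measurable. By Lemma \ref{lm:block} for $Z$, the new integrand satisfies the same bound. Hence $\limsup_N\sum_{J<j\le L}|S_j|\le C_F2^{-\eps J}$.

The quantity in the statement does not depend on $L$, and we let $L\to\infty$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $0<\beta<\min(\gamma,3/2)$. Let $\sigma\in C^\gamma$ be uniformly elliptic, let $b\in\shc^{(-\beta)+}$ and let $u_0\in C(\T;\R^d)$.
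\begin{enumerate}
\item MP$(\sigma,b,u_0)$ has exactly one solution $\P$. It satisfies $\|K_{s,t}(x)\|_m\le C(t-s)^{5/8}$ for every $m$.
\item Let $\sigma^{(n)}$ be bounded in $C^\gamma$ and elliptic uniformly in $n$. Suppose that $\sigma^{(n)}\to\sigma$ and $u_0^{(n)}\to u_0$ uniformly, and that $b^{(n)}\to b$ in $\shc^{(-\beta)+}$. Then the solutions of MP$(\sigma^{(n)},b^{(n)},u_0^{(n)})$ converge weakly to $\P$ on $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lowering $\gamma$ if necessary, we may suppose that Assumptions \ref{ass:exp}--\ref{ass:b} hold. Existence and the moment bound follow from Proposition \ref{pr:exist} and \eqref{eq:unif}. For $\gamma\ge1$, uniqueness is Proposition \ref{pr:uniq1}.

Let $\gamma<1$ and $0=s_0<\cdots<s_{n+1}\le T$. Suppose that two solutions give the same law to $(Z_{s_0},\ldots,Z_{s_n})$, which is true for $n=0$. We apply Proposition \ref{pr:test} on $[s_n,s_{n+1}]$, where $\Xi$ is a bounded function of this vector. The expectation of $\Xi\,Q^{J,N}_{s_{n+1}-s_n}F(\Pi Z_{s_n})$ is the same under both solutions. Letting $N\to\infty$ and then $J\to\infty$, so is the expectation of $\Xi F(Z_{s_{n+1}})$. Cylindrical functions determine finite measures on $C(\T;\R^d)$, so the two solutions coincide by induction.

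Every solution is therefore regular, and item 2 follows from Proposition \ref{pr:exist} and uniqueness.
\end{proof}

The particle estimate also gives a quantitative strong Feller property.

\begin{corollary}
Suppose moreover that $\beta<1$, and let $\P$ and $\P'$ be the solutions starting from $u_0$ and $u_0'$. Then, for $0<t\le T$,
\[
\|\P\circ Z_t^{-1}-\P'\circ Z_t^{-1}\|_{TV}\le Ct^{-3/4}\|u_0-u_0'\|_{L^1}.
\]
\end{corollary}

\begin{proof}
We may suppose $\gamma\le1$. Theorem \ref{thm:grad} and Proposition \ref{pr:test} with $s=0$ give
\[
|\E F(Z_t)-\E'F(Z_t)|\le Ct^{-3/4}\|F\|_\infty\|u_0-u_0'\|_{L^1}
\]
for cylindrical $F$. For any finite measure, a Borel function bounded by $1$ is an $L^1$ limit of cylindrical functions bounded by $1$. The result follows.
\end{proof}

\section{Optimality of the exponents}\label{sc:sharp}

Outside \eqref{eq:range}, two fast oscillations can resonate and create a macroscopic drift. For finite-dimensional equations an obstruction of this kind is known, see \cite{KP}. Assumption \ref{ass:exp} is dropped in this section. It was not used in Lemmata \ref{lm:fluct} and \ref{lm:reg}.

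\begin{theorem}\label{thm:sharp}
Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $d\ge1$ and $0<\gamma<\min(\beta,3/2)$;
\item[(ii)] $d\ge2$ and $\beta>3/2$.
\end{itemize}
Then there are smooth coefficients with $\sigma^{(n)}\to{\rm Id}$ in $C^\gamma$ and $\|b^{(n)}\|_{-\beta}\to0$, such that the solutions of \eqref{eq:SHE} with $u_0=0$ do not converge in law to the solution for $\sigma={\rm Id}$, $b=0$. In case (ii) one can take $\sigma^{(n)}={\rm Id}$.
\end{theorem}

\begin{proof}
Adding independent linear components, we may suppose $d=1$ in case (i) and $d=2$ in case (ii). In case (i) we fix $\gamma<\alpha<\min(\beta,3/2)$ and, for large $n$, set
\[
\sigma^{(n)}(z)^2=1+n^{-\alpha}\cos(nz),\qquad b^{(n)}(z)=n^\alpha\cos(nz).
\]
In case (ii) we put $\alpha=3/2$, $\sigma^{(n)}={\rm Id}$ and $b^{(n)}(z)=n^\alpha(\sin(nz_1),\cos(nz_1))$. The coefficients converge as required.

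In both cases the first component $u$ of the solution solves a closed scalar equation. Its drift $f$ and squared noise coefficient $a$ satisfy $|f|\le n^\alpha$ and $|a-1|\le n^{-\alpha}$. Let $U_n$ be the integral over $\T$ of the last component at time $T$. Then
\[
\E U_n=\int_0^T\!\!\int\mu_n(t,x)dx\,dt,\qquad\mu_n(t,x)=n^\alpha\E\cos(nu_t(x)).
\]
For the linear equation the corresponding variable is centred. It thus suffices to show that $(U_n)$ is bounded in $L^2$ and that $\limsup_n\E U_n<0$.

\emph{Step 1: an identity.} Fix $t>0$ and $x$. Let $e_n(\theta)=\exp(-n^2q(\theta)/2)$, with $q$ as in \eqref{eq:kernel}. The process $Y_r=P_{t-r}u_r(x)$ is a semimartingale. It\^o's formula for $e_n(t-r)e^{inY_r}$ gives
\begin{equation}\label{eq:res}
\begin{split}
\E_se^{inu_t(x)}=e_n(t-s)e^{inY_s}+\int_s^t\!\!\int e_n(t-r)\,\E_s\Big[&e^{inY_r}\Big(in\,p_{t-r}(x-y)f(u_r(y))\\
&-\frac{n^2}2p_{t-r}(x-y)^2\big(a(u_r(y))-1\big)\Big)\Big]dy\,dr.
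\end{split}
\end{equation}
We have $\int_0^Te_n\le Cn^{-4}$ and $\int_0^T\frac{n^2}2e_n(\theta)\|p_\theta\|_{L^2}^2d\theta\le1$. Since $\alpha\le3/2$, it follows that
\begin{equation}\label{eq:res2}
n^\alpha|\E_se^{inu_t(x)}|\le n^\alpha e_n(t-s)+C.
\end{equation}
For $t-s=n^{-3}$ the right-hand side is bounded. Lemma \ref{lm:fluct} with $\tau=n^{-3}$ shows that the drift term of each component satisfies $\|K_{s,t}(x)\|_2\le C(t-s)^{1/2}$. So $(U_n)$ is bounded in $L^2$. By Lemma \ref{lm:reg},
\begin{equation}\label{eq:res3}
\|K_r(x)-K_r(y)\|_2\le C|x-y|^{3/4}.
\end{equation}

\emph{Step 2: the resonance.} We take the real part of \eqref{eq:res} with $s=0$, and write $\theta=t-r$. In case (i) the term containing $f$ contributes $O(n^{2\alpha-3})=o(1)$ to $\mu_n$. In case (ii) the term containing $a-1$ vanishes. Therefore
\[
\mu_n(t,x)=o(1)-\frac12\int_0^t\!\!\int\E\big[\cos n(u_r(y)-Y_r)\pm\cos n(u_r(y)+Y_r)\big]\pi_n(d\theta,dy).
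\]
In case (i) the sign is $+$ and $\pi_n$ has density $\frac{n^2}2e_n(\theta)p_\theta(x-y)^2$. In case (ii) the sign is $-$ and the density is $n^4e_n(\theta)p_\theta(x-y)$.

Put $\theta=n^{-4}\bar\theta$ and $y=x+n^{-2}\bar y$. By \eqref{eq:kernel} and dominated convergence, in these variables $\pi_n$ converges in total variation to a non-zero finite measure on $(0,\infty)\times\R$, which does not depend on $(t,x)$. We fix $(\bar\theta,\bar y)$ and study the two cosines.

Consider first $n(u_r(y)-Y_r)$. By \eqref{eq:res3}, its drift part is $O(n^{-1/2})$ in $L^2$. By \eqref{eq:incr}, replacing the noise coefficient by $1$ in its stochastic part costs $O(n^{-\alpha})$. What remains is a centred Gaussian variable of variance at most $C(\bar\theta^{1/2}+|\bar y|)$. Hence
\[
\liminf_n\E\cos n(u_r(y)-Y_r)\ge e^{-C(\bar\theta^{1/2}+|\bar y|)}.
\]

Next fix $R>0$ and put $\tau=Rn^{-4}$. The variable $n(u_r(y)+Y_r)$ is the sum of an $\shf_{r-\tau}$-measurable variable, an independent centred Gaussian variable, and an error whose $L^2$ norm is at most $C_R(n^{\alpha-3}+n^{-\alpha})$. Since heat kernels are non-negative, the Gaussian variable has variance at least $n^2q(\tau)\ge c\sqrt R$. Letting $n\to\infty$ and then $R\to\infty$, we get $\E\cos n(u_r(y)+Y_r)\to0$.

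By Fatou's lemma $\limsup_n\mu_n(t,x)\le-c$, where $c>0$ does not depend on $(t,x)$. By \eqref{eq:res2}, $\mu_n(t,x)-n^\alpha e_n(t)\le C$, and $\int_0^Tn^\alpha e_n\to0$. A second use of Fatou's lemma gives $\limsup_n\E U_n\le-cT$.
\end{proof}

\appendix
\section*{Appendices}

\section{Auxiliary results on the lattice heat kernel}\label{app:A}

\subsection{Kernel bounds}

The heat kernel of $N^{-1}\mathbb Z$ is
\[
\bar p_t(x)=\frac1{2\pi}\int_{-\pi N}^{\pi N}e^{i\xi x}e^{-tN^2(1-\cos(\xi/N))}d\xi.
\]
The integrand is periodic and entire, so we may replace $\xi$ by $\xi+i\vartheta$, where $\vartheta={\rm sgn}(x)/\ell(t)$. Since $|\vartheta|\le N$,
\[
{\rm Re}\cos((\xi+i\vartheta)/N)\le\cos(\xi/N)+\vartheta^2/N^2.
\]
As $t\vartheta^2\le1$, the new integrand is bounded by $e^{1-|x|/\ell(t)}e^{-ct\xi^2}$. The differences $\nabla^\pm f=N(f(\cdot\pm1/N)-f)$ multiply it by at most $C(|\xi|+1/\ell(t))$. Therefore
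\begin{equation}\label{eq:bar}
\bar p_t(x)+\ell(t)|\nabla^\pm\bar p_t(x)|\le C\ell(t)^{-1}e^{-|x|/\ell(t)}.
\end{equation}
Periodisation gives the upper bounds in \eqref{eq:kernel}. On $\T_N$ we also have
\[
p_t^N(x)=\sum_{-N/2<k\le N/2}e^{2\pi ikx}e^{-tN^2(1-\cos(2\pi k/N))}.
\]
This gives $\|p^N_t\|_{L^2}^2\ge c/\ell(t)$, hence the lower bound in \eqref{eq:kernel}. By dominated convergence in $k$, it also gives the uniform convergence used in Section \ref{sc:WP}. Finally, the underlying random walk jumps at rate $N^2$, so $\bar p_t(x)\le N^3t$ for $x\ne0$.

\subsection{Proof of Lemma \ref{lm:profile}}

Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $\zeta_s=\zeta(\cdot/\rho(s))$, and let $h_s$ be the periodisation of $\zeta_s\bar p_s$. Then $\psi_s$ is the periodisation of
\[
\bar\psi_s=\bar p_s\partial_s\zeta_s-\tfrac12\bar p_s\Delta\zeta_s-\tfrac12\sum_\pm\nabla^\pm\zeta_s\nabla^\pm\bar p_s.
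\]
Since $2/N\le\rho(s)\le2$, this function is supported in $\{\rho(s)/2\le|x|\le3\rho(s)\}$, and the periodisation involves a bounded number of terms. It remains to bound $\bar\psi_s$.

Write $\ell=\ell(s)$. We have $|\partial_s\zeta_s|+|\Delta\zeta_s|\le C\ell^{-2}$ and $|\nabla^\pm\zeta_s|\le C\ell^{-1}$. By \eqref{eq:bar},
\[
|\bar\psi_s|\le C\ell^{-3}\exp(-\ell^{-\eps/4})\le C\ell^7,
\]
which suffices when $s\ge N^{-2}$. For $s<N^{-2}$ the function $\zeta_s$ does not depend on $s$, and
\[
\bar\psi_s(x)=-\frac{N^2}2\sum_\pm\big(\zeta_s(x\pm\tfrac1N)-\zeta_s(x)\big)\bar p_s(x\pm\tfrac1N).
\]
The value $\bar p_s(0)$ does not appear, since $\zeta_s=1$ at $0$ and $\pm1/N$. So $|\bar\psi_s|\le CN^5s$. The geometric mean of the two bounds is $Cs^{1/2}/N=Cs^{1/2}\ell(s)$. \qed

\section{Proof of Lemma \ref{lm:reg}}\label{app:B}

Put $\theta_k=2^{-k}t$. Then, in $L^m$,
\[
K_t(x)=\sum_{k\ge1}P_{\theta_k}K_{t-2\theta_k,t-\theta_k}(x).
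\]
Since $\|p_\theta(x-\cdot)-p_\theta(y-\cdot)\|_{L^1}\le C(|x-y|/\sqrt\theta)^{3/4}$, we obtain
\[
\|K_t(x)-K_t(y)\|_m\le CL|x-y|^{3/4}\sum_k\theta_k^{1/8}\le CL|x-y|^{3/4}.
\]
The bound in time follows from this and from $K_t-K_s=K_{s,t}+(P_{t-s}K_s-K_s)$. If $m\ge8$, then $3m/8>2$, and Kolmogorov's criterion gives the bound on the supremum. \qed

\end{document}
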